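\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ann}{\mathbb{A}}
\newcommand{\ot}{\operatorname{ot}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\std}{\mathrm{std}}

\begin{document}
\title{Infinite non-simplicity of codimension 2 contact submanifolds}
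\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a closed codimension $2$ contact submanifold of a closed contact manifold of dimension at least five. If $V$ is rationally null-homologous, we show that its formal isotopy class contains infinitely many contact embeddings with pairwise non-contactomorphic complements. Nothing is assumed about either contact structure. In particular, every formal class of codimension $2$ contact embeddings into a sphere contains infinitely many contact isotopy classes. This includes the remaining case of a conjecture of Casals and Etnyre. As a step in the proof, we show that every almost-contact structure on a closed manifold of dimension at least five is homotopic to a tight contact structure.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
This paper concerns the number of contact isotopy classes in a formal class of codimension $2$ contact embeddings. C\^ot\'e and Fauteux-Chapleau \cite[Thm.~1.7]{CF} proved that this number is at least two for the binding of a supporting open book in an overtwisted manifold. We prove that it is infinite, for any closed ambient contact manifold of dimension at least five and any null-homologous submanifold.

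The embeddings are distinguished by an elementary invariant of their complements. For a connected contact manifold $E$, set
\[
\ot(E):=\min\{d \mid E \text{ has a connected overtwisted cover of degree } d\}\in\{1,2,\dots,\infty\}.
\]

\begin{definition}\label{def:unbounded}
A closed co-oriented codimension $2$ submanifold $V$ of a closed connected oriented manifold $Y$ has an \emph{unbounded meridian} if the meridian of some component of $V$ has arbitrarily large order in finite quotients of $\pi_1(Y-V)$.
\end{definition}

This holds if $V\neq\emptyset$ is rationally null-homologous, or more generally if the classes of its components $V_i$ are linearly dependent over $\Q$. Indeed, some cycle $\sum a_iV_i$ with $a_1\neq 0$ then bounds an integral chain. Intersection with this chain is a homomorphism $\pi_1(Y-V)\to\Z$ sending the meridian of $V_1$ to $\pm a_1$.

\begin{theorem}\label{thm:main}
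Let $(Y,\xi)$ be a closed connected contact manifold of dimension $2n-1\geq5$. Let $i:(V,\zeta)\to(Y,\xi)$ be a codimension $2$ contact embedding of a closed manifold, whose image has an unbounded meridian. For every $d\geq1$ there is a contact embedding $j_d:(V,\zeta)\to(Y,\xi)$, formally isotopic to $i$, such that
\[
d<\ot\bigl(Y-j_d(V)\bigr)<\infty .
\]
Hence the formal class of $i$ contains infinitely many contact embeddings whose complements are tight and pairwise non-contactomorphic. No two of them are contact isotopic, even after reparametrization.
\end{theorem}

\subsection{Applications to contact embeddings}
The first formally isotopic but non-isotopic contact embeddings in high dimensions were found by Casals and Etnyre \cite{CaE}. They are two embeddings of the unit cotangent bundle $S^*S^{n-1}$ into $(S^{2n-1},\xi_\std)$. A conditional second proof for $n$ even is \cite[Thm.~1.8]{CF}. Casals and Etnyre conjectured that there are infinitely many such embeddings \cite[Conj.~1.5]{CaE}. Zhou \cite{Zh} proved this for $n\geq4$, and found three embeddings for $n=3$.

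Theorem \ref{thm:main} and the existence $h$-principle of \cite{CPP} give the following.

\begin{corollary}\label{cor:sphere}
Let $(Y,\xi)$ be a closed connected contact manifold of dimension $2n-1\geq5$ with $b_2(Y)=0$. Let $(V,\zeta)$ be any non-empty closed contact manifold of dimension $2n-3$. Then every formal class of contact embeddings $(V,\zeta)\to(Y,\xi)$ contains infinitely many contact isotopy classes. In particular, the Casals--Etnyre conjecture holds for all $n\geq3$.
\end{corollary}

In other ambient manifolds, the strongest results we know of, besides \cite{CF}, are due to Avdek \cite[Thms.~1.5--1.7]{Av2}. He finds a second isotopy class for the standard unknot in a tight manifold and for every binding. He does the same for the boundary of a Liouville hypersurface when the ambient manifold is weakly fillable or has non-zero contact homology. All these submanifolds are null-homologous.

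\begin{corollary}\label{cor:binding}
In any closed connected contact manifold of dimension at least five, each of the following has infinitely many contact isotopy classes in its formal class: the standard contact unknot, the binding of a supporting open book, the contact pushoff of a closed Legendrian, and the boundary of a Liouville hypersurface.
\end{corollary}

In the earlier results just quoted, $(V,\zeta)$ is fillable. In Theorem \ref{thm:main} it may be overtwisted.

\begin{remark}
We have not been able to remove the hypothesis on the meridian. Our invariant says little when $Y-V$ has few finite covers. In particular, \cite[Thm.~1.7]{CF} also allows handles to be attached away from a binding. Handles of index $2$ can kill the meridian, and Theorem \ref{thm:main} does not apply to those examples.
\end{remark}

\subsection{Existence of tight contact structures}
The proof requires a tight contact structure on a branched cover of $Y$, whose topology we do not control. We therefore prove the following.

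\begin{theorem}\label{thm:tight}
Every almost-contact structure on a closed connected manifold of dimension at least five is homotopic to a contact structure with non-zero contact homology, and hence to a tight one.
\end{theorem}

Tight structures were known to exist when the bordism obstruction to Stein fillability of Bowden--Crowley--Stipsicz \cite{BCS} vanishes, and on products with $T^2$ by Avdek--Zhou \cite{AZ}. In the main theorem of Bowden--Gironella--Moreno--Zhou \cite{BGMZ}, their existence is a hypothesis. We are not aware of an earlier proof in general.

\subsection{Strategy and related constructions}
We first arrange that $Y-V$ contains a thin set $Z$ encircling $V$, near which all covers of high degree are overtwisted. We then fix a branched cover $\hat Y\to Y$ and attach to $\hat Y$ a smoothly cancelling pair of Weinstein handles which makes contact homology non-zero. The handles avoid the preimages of $V$ and $Z$, and they can be projected to $Y$. We position the critical attaching sphere so that its projection has a loose chart centered on $V$. Downstairs, the handles are then flexible and do not change $(Y,\xi)$. Upstairs, the loose chart is unwound by the branching.

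\begin{example}
The following shows how the branched cover can be tight when $V$ is overtwisted. The reflection $x_n\mapsto -x_n$ of $S^{n-1}$ induces a contact involution of the open book $\ob(T^*S^{n-1},\tau^{-1})$, where $\tau$ is the Dehn twist. Its fixed locus $\ob(T^*S^{n-2},\tau^{-1})$ is overtwisted. Near the zero section of a page lie two Legendrian spheres $j^1(\pm\epsilon x_n)$. They are disjoint, miss the fixed locus, and are exchanged by the involution. Surgery on one of them cancels $\tau^{-1}$, so equivariant surgery on both gives a Stein fillable manifold. Thus the double branched cover along an overtwisted submanifold need not be overtwisted, contrary to what \cite[Thm.~1.8 and Sec.~1.4]{Av2} might suggest. We use no result of that paper.
\end{example}

Several ingredients adapt earlier ideas.
\begin{itemize}
\item Casals and Etnyre \cite{CaE} distinguished embeddings by branched covers. Niederkr\"uger and Presas \cite{NP} observed that covers enlarge neighborhoods of overtwisted submanifolds.
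\item Surgery on a Legendrian which is loose in $Y$ but not in $Y-V$ appears in \cite[Sec.~12.3]{CF}.
\item Proposition \ref{prop:sphere} uses Lazarev's method \cite{La} of attaching two cobordisms to one overtwisted manifold. Lemma \ref{lem:model} is a form of the Weinstein concordances of \cite{CMP}.
\item The cobordism in Proposition \ref{prop:hyper} is related to those of Avdek \cite{Av1} and Klukas \cite{Kl}, and its convex end is an analog of a spinal open book \cite{LVW}. Passing from it to Theorem \ref{thm:tight} follows the surgery-theoretic method of \cite{BCS}, which is also used to produce tight structures in \cite{BGMZ}.
\end{itemize}

\subsection{Notation and conventions}
Throughout, $n\geq3$. Contact structures are co-oriented. An almost-contact structure $\eta$ is a co-oriented hyperplane field with a conformal symplectic structure, and $\Fr(\eta)$ is its bundle of conformally symplectic frames. Contact structures are called \emph{homotopic} if they are homotopic as almost-contact structures. ``Rel $A$'' means fixed on a neighborhood of $A$.

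A formal contact embedding is a smooth embedding $f$, covered by a path of bundle monomorphisms $F_s$ from $df$ to a map which pulls back the almost-contact structure of the target to that of the source.

Cobordisms go from the concave end to the convex end, which is opposite to the convention of \cite{CF}. Legendrian spheres are parametrized, and $N_L$ is the result of Legendrian surgery on $L\subset N$. We put $S^1=\R/\Z$. On $\C$ we write $w=u+iv=\sqrt{\rho/\pi}\,e^{2\pi i\theta}$, and set
\[
\lambda_\C=\rho\,d\theta=\tfrac12(u\,dv-v\,du),\qquad D(a)=\{\rho\leq a\}.
\]
We use the neighborhood, isotopy extension and contact disk theorems \cite[Ch.~2]{Ge} without comment.

\section{Geometric preliminaries}

\subsection{Flexibility}
We rely on the following results.

\begin{theorem}[{\cite[Thm.~1.2]{BEM}}]\label{thm:bem}
Let $M$ be a closed manifold and $A\subset M$ a closed set with non-empty connected complement. An almost-contact structure which is genuine near $A$ is homotopic rel $A$ to a contact structure overtwisted on $M-A$. Two contact structures which are overtwisted on $M-A$ and homotopic rel $A$ are isotopic rel $A$.
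\end{theorem}

\begin{theorem}[{\cite[Thm.~1.1 and Sec.~3]{CMP}}]\label{thm:cmp}
\textup{(a)} If $(O,\ker\alpha)$ is overtwisted, then so is $(O\times D(R),\ker(\alpha+\lambda_\C))$ for $R$ large.
\textup{(b)} Contact $(+1)$-surgery on a loose Legendrian sphere yields an overtwisted manifold.
\end{theorem}

\begin{theorem}[{\cite[Thm.~2]{CPP}; see also \cite{HH}}]\label{thm:cpp}
Every codimension $2$ formal contact embedding of a closed contact manifold into a contact manifold of dimension at least five, closed or open, is formally isotopic to a contact embedding.
\end{theorem}

\begin{theorem}[{\cite[Thms.~13.1 and 14.1]{CE1}, \cite[Sec.~6]{CE2}}]\label{thm:ce}
\textup{(a)} Let $X^{2n}$ be an almost-complex cobordism built on its negative end with handles of index at most $n$. Let $\xi_-$ be a contact structure on that end in the induced almost-contact class. Then $X$ has a Weinstein structure in the given homotopy class which induces $\xi_-$.

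\textup{(b)} A flexible Weinstein structure on $Y^{2n-1}\times[0,1]$ is Weinstein homotopic, rel $Y\times\{0\}$, to one whose Morse function is the projection to $[0,1]$.
\end{theorem}

We recognize loose Legendrians by the following consequence of the definition of a loose chart \cite{Mu}, \cite[Sec.~7.7]{CE1}. Let $Q\subset(\R\times\C,dz+\lambda_\C)$ be a contact box containing the standard zigzag arc $\Gamma$. Let $(Q_t,\Gamma_t)$ be its image under $(z,w)\mapsto(t^2z,tw)$. If $U\subset T^*S$ is a fixed neighborhood of the zero section and $\dim S\geq1$, then
\begin{equation}\label{eq:loose}
(U\times Q_t,\ S\times\Gamma_t)\ \text{ contains a loose chart for all small } t>0 .
\end{equation}

\subsection{Contact homology}
We use the contact homology algebra $CH(M)$ over $\Q$ of a closed contact manifold, as constructed by Pardon \cite{Pa}. It vanishes if $M$ is overtwisted \cite{BvK,CMP}. A Liouville cobordism from $M_-$ to $M_+$ induces a unital map $CH(M_+)\to CH(M_-)$, so
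\begin{equation}\label{eq:monotone}
CH(M_-)\neq0\quad\Longrightarrow\quad CH(M_+)\neq0 .
\end{equation}
The next fact is well known.

\begin{lemma}\label{lem:hypertight}
If $M$ has a possibly degenerate contact form $\alpha$ without contractible closed Reeb orbits, then $CH(M)\neq0$.
\end{lemma}

\begin{proof}
Suppose $CH(M)=0$, and fix a non-degenerate form $\alpha_0>2\alpha$. In its chain complex, $1$ is the boundary of an element of some action $T$. Choose non-degenerate forms $\alpha_i\to\alpha$ for the same contact structure. The cobordism chain maps from $\alpha_0$ to $\alpha_i$ are unital and do not increase action. By the Leibniz rule, $\alpha_i$ has an orbit of period at most $T$ whose differential has non-zero constant term. This orbit is contractible. A subsequence of these orbits converges to a contractible orbit of $\alpha$, a contradiction.
\end{proof}

\subsection{Cancelling handles}
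Attach a cancelling pair of Weinstein handles, of indices $n-1$ and $n$, to the standard ball. Let $\Theta\cong S^{n-1}\times S^n$ be the contact level between them, and let $L_0\subset\Theta$ be the attaching sphere of the second. Thus $\Theta_{L_0}=(S^{2n-1},\xi_\std)$. Connected sums with $\Theta$ are taken away from $L_0$. For any contact manifold $N$, the sum $N\#\Theta$ results from attaching an $(n-1)$-handle in a Darboux ball. A Legendrian sphere $L\subset N\#\Theta$ thus determines a Weinstein cobordism $X(N,L)$ from $N$ to $(N\#\Theta)_L$ with two handles.

\begin{lemma}\label{lem:cancel}
Let $N$ be closed, and let $A\subset N$ be a compact set with connected complement. If $L$ is homotopic to $L_0$ in $(N-A)\#\Theta$, then $X(N,L)$ is diffeomorphic to $N\times[0,1]$ rel $N\times\{0\}\cup A\times[0,1]$.
\end{lemma}

\begin{proof}
Choose a compact connected domain $E\subset N-A$ such that $E\#\Theta$ contains the homotopy. Homotopic attaching maps give the same simple homotopy type rel $E$, so the inclusion $E\to X(E,L)$ is a simple homotopy equivalence. Seen from the other end, the handles have indices $n,n+1\geq3$, so that end also includes by an isomorphism on $\pi_1$. Hence $X(E,L)$ is an $s$-cobordism rel boundary of dimension $2n\geq 6$, and is a product.
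\end{proof}

\subsection{Branched covers}\label{ss:branched}
Let $V$ be a closed codimension $2$ contact submanifold of a closed contact manifold $N$. Near $V$ we have a contact form $\alpha_V+\rho\,\vartheta$, where $\vartheta$ is any chosen connection form on the normal circle bundle $P$. Let $p$ be a finite cover of $N-V$. Over a punctured neighborhood of $V$, each component of the cover is $(0,\epsilon)\times\hat P$. Here $\hat P$ is a circle bundle whose fibers cover those of $P$ with some degree $k$. The pulled back form is $\alpha_V+\hat\rho\,\hat\vartheta$, where $\hat\rho=k\rho$ and $\hat\vartheta=p^*\vartheta/k$ is a connection form on $\hat P$.

Adding zero sections therefore embeds the cover as an open subset of a closed contact manifold $\hat N$. The map $p$ extends continuously to $\hat N\to N$, and $\hat V=p^{-1}(V)$ is a contact submanifold. We take $\vartheta$ flat near one point of each component of $V$. Near such a point and its preimages there are charts in $(\R^{2n-3}\times\C,\ dz-y\,dx+\lambda_\C)$ in which
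\begin{equation}\label{eq:branch}
p(z,x,y,\rho,\theta)=(z,x,y,\rho/k,k\theta).
\end{equation}

\section{Tight contact structures}

\subsection{A cobordism to a hypertight manifold}

\begin{proposition}\label{prop:hyper}
Let $(Y,\xi)$ be a closed connected contact manifold of dimension $2m-1\geq1$. There are a connected Liouville cobordism $(X,\lambda_X)$ from $(Y,\xi)$ to a contact manifold $Y^+$, a retraction $r:X\to Y$, and a map $h:X\to T^m$ such that:
\begin{itemize}
\item[(i)] the complex vector bundles $TX$ and $r^*\xi$ are stably isomorphic;
\item[(ii)] $h=0$ near $Y$;
\item[(iii)] $h\circ\gamma$ is non-contractible for every closed Reeb orbit $\gamma$ of $\lambda_X|_{Y^+}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $(\Ann,\beta)$ be the Liouville annulus obtained from $D=(D(1),\lambda_\C)$ by attaching a collar and a $1$-handle, and put $P=\Ann-\operatorname{int}D$. Choose a retraction $q:\Ann\to D$ which restricts to a smooth map $P\to\partial D$. Choose a homotopy equivalence $g:\Ann\to S^1$ which vanishes near $D$.

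We argue by induction. For $m=1$, take $(X,r,h)=(P,q,g)$.

Let $m\geq2$. By Giroux--Mohsen \cite{Gi} (see also \cite{HH} and \cite[Sec.~7.3]{Ge}), $(Y,\xi)$ is the open book of a Weinstein domain $(W,\lambda)$ and an exact symplectomorphism $\phi$ supported in the interior. We may take $\partial W$ connected; this is automatic for $m\geq3$, and is achieved by stabilizing for $m=2$. Thus $\phi^*\lambda=\lambda+df$ with $f=0$ near $\partial W$. The mapping torus $W_\phi=W\times[0,1]/(x,1)\sim(\phi(x),0)$ carries the form $\lambda_\phi=\lambda+d(\chi(\theta)f)$, where $\chi=0$ near $0$ and $\chi=1$ near $1$. For $K$ large, $(Y,\xi)$ is obtained by rounding the corner of
\begin{equation}\label{eq:ob}
(W_\phi,\ \lambda_\phi+K\,d\theta)\ \cup\ (\partial W\times D,\ \lambda+K\lambda_\C).
\end{equation}

\emph{Step 1: the cobordism.} Apply the induction hypothesis to $\partial W$, obtaining $(C,r_C,h_C)$. After rescaling $C$ and adding a piece of symplectization to its concave end, we can form the Liouville domain $(W',\lambda)=W\cup C$. Extend $\phi$ by the identity and $f$ by zero. Extend $r_C$ by the identity to $r':W'\to W$, and $h_C$ by zero to $h':W'\to T^{m-1}$. Then $r'\phi=\phi r'$ and $h'\phi=h'$.

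Let $E\to P$ be the pullback of $W'_\phi\to S^1=\partial D$ under $q$. It contains $C\times P$, and we set
\[
X=E\cup_{C\times\partial D}(C\times D).
\]
Define $\lambda_X=q^*\lambda_\phi+K\beta$ on $E$ and $\lambda_X=\lambda+K\beta$ on $C\times D$. In flat local trivializations we have $\lambda_X=\lambda+K\beta+dF$, where $F=(\chi\circ q)f$ is independent of $K$ and vanishes near $C\times\Ann$. Hence $d\lambda_X=d\lambda+K\,d\beta$ is symplectic. The $\Ann$-component of its Liouville field differs from the Liouville field of $\beta$ by $O(1/K)$. Near $C\times\Ann$, the Liouville field is that of the product.

For $K$ large, it therefore points inward along \eqref{eq:ob} and outward along
\[
Y^+=E|_{\partial\Ann}\ \cup\ (\partial W'\times\Ann).
\]
Near each corner there are collar coordinates $s,t>0$ with $\lambda_X=s\alpha+t\,d\theta$, where $\alpha$ is the contact form of $\partial W$ or $\partial W'$. We round the corners along curves $(s(\sigma),t(\sigma))$ with $s'\leq0\leq t'$. This makes $X$ a Liouville cobordism from $Y$ to $Y^+$.

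\emph{Step 2: the retraction.} In flat trivializations put $r(x,a)=(r'(x),q(a))$. This is well defined because $r'$ commutes with $\phi$, and it retracts $X$ onto \eqref{eq:ob}. By induction there is a stable isomorphism $TC\cong r_C^*(TC|_{\partial W})$. After composing with the pullback of the inverse of its restriction to $\partial W$, it is the identity over $\partial W$. Extend it by the identity over $W$. The resulting stable isomorphism $TW'\cong r'^*TW$ commutes with $d\phi$. Since $TX$ is the sum of the vertical bundle and the trivial bundle $T\Ann$, we get a stable isomorphism $TX\cong r^*(TX|_Y)$. This proves (i).

\emph{Step 3: the Reeb orbits.} Put $h(x,a)=(h'(x),g(a))$, which satisfies (ii). The manifold $Y^+$ is the union of three pieces, each invariant under the Reeb flow.
\begin{itemize}
\item On $E|_{\partial\Ann}$ the Reeb field is transverse to the fibers, since they are symplectic. So $g$ has non-zero degree on every closed orbit.
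\item On $\partial W'\times\Ann$ the Reeb field is the Reeb field $R$ of $\partial W'$. So $h'$ is non-contractible on every closed orbit, by induction.
\item On the rounded corner the Reeb field is a positive multiple of $t'R-s'\partial_\theta$, and $\sigma$ is constant along orbits. The first conclusion holds where $s'\neq0$, and the second where $s'=0$.
\end{itemize}
This proves (iii).
\end{proof}

\subsection{Reversing the cobordism}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
By Theorem \ref{thm:bem}, the given class on $Y^{2n-1}$ contains a contact structure $\xi$. Take $X$, $Y^+$ and $r$ from Proposition \ref{prop:hyper}. By Lemma \ref{lem:hypertight}, $CH(Y^+)\neq0$.

Consider the bordism theory of manifolds equipped with a map to $Y$ and a stable isomorphism of their tangent bundle with the pullback of $\xi$; see \cite[Sec.~2]{BCS}. Such manifolds are stably complex. By (i), $(Y,\mathrm{id})$ is bordant to $(Y^+,r)$, where both carry the stable complex structures given by their contact structures. Bordism is symmetric, so there is also a bordism $(X',r')$ from $(Y^+,r)$ to $(Y,\mathrm{id})$.

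By surgery below the middle dimension in the interior \cite[Prop.~4]{Kr}, \cite[Sec.~2.1]{BCS}, we may assume that $r':X'\to Y$ is $n$-connected. Since $r'|_Y=\mathrm{id}$, the pair $(X',Y)$ is then $(n-1)$-connected. So is $(X'',Y)$, where $X''$ is the complement of an open ball in the interior of $X'$. Wall's theorem \cite[Thm.~3]{Wa} states that a cobordism which is $l$-connected relative to one end, with $l$ at most its dimension minus $4$, can be built on that end with handles of index greater than $l$. It applies because $n-1\leq2n-4$. Dually, $X''$ is built on $Y^+\sqcup S^{2n-1}$ with handles of index at most $n$.

The map $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected. Hence the stable complex structure of $X'$ reduces, away from the ball, to an almost-complex structure which induces the given almost-contact structures on $Y^+$ and $Y$. The structure induced on $S^{2n-1}$ extends stably over the ball, so it is stably homotopic to $\xi_\std$. By \cite[Thm.~1.2]{BCS}, whether an almost-contact class in dimension at least five contains a Stein fillable structure depends only on its stable class. So our class on $S^{2n-1}$ contains a Stein fillable structure.

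Apply Theorem \ref{thm:ce}(a) to $X''$ and fill the sphere. We obtain a Weinstein cobordism from $Y^+$ to $(Y,\xi')$, with $\xi'$ homotopic to $\xi$. By \eqref{eq:monotone}, $CH(Y,\xi')\neq0$.
\end{proof}

\section{Virtually overtwisted rings}

\subsection{The model}
A Lutz twist along a transverse knot in $\R^3$ produces a compact ball $B^3$ with a contact form $\alpha_3$, containing an overtwisted open solid torus $O$ on which $\alpha_3=h_1(r)\,dz+h_2(r)\,d\varphi$. The Reeb field is tangent to the tori $\{r=\mathrm{const}\}$, so its flow $\Phi_t$ is complete on $O$. By Theorem \ref{thm:cmp}(a), we may fix $R$ such that $O\times D(R)^{n-2}$ is overtwisted. Let $(B,\alpha_B)$ be the $(2n-3)$-ball $B^3\times D(R)^{n-3}$ with the product form, and set
\[
Z_a=B\times\partial D(a)\ \subset\ (B\times\C,\ \alpha_B+\lambda_\C).
\]

\begin{definition}
An \emph{$a$-ring} in $(N^{2n-1},\xi)$ is the image of $Z_a$ under a given contact embedding of a neighborhood of $Z_a$. Its \emph{core} is the image of $\{b\}\times\partial D(a)$, for a fixed interior point $b\in B$. The model contact structure splits as $\ker\alpha_B\oplus T\C$. A frame of $\ker\alpha_B$ at $b$ and the constant frame of $T\C$ lift the core to a loop in $\Fr(\xi)$, the \emph{framed core}. The ring is \emph{untwisted} if its framed core is contractible.
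\end{definition}

A ring has arbitrarily small neighborhoods which are smooth tubular neighborhoods of its core. In particular, it does not separate.

\begin{lemma}\label{lem:ring}
\textup{(a)} There is $\delta>0$ such that a neighborhood of $B\times D(\delta)$ embeds in every contact manifold of dimension $2n-1$.

\textup{(b)} Suppose that $N$ is connected and contains a ring. Then every finite regular cover of $N$ in whose deck group the core has sufficiently large order is overtwisted.
\end{lemma}

\begin{proof}
(a) By Theorem \ref{thm:bem}, $B$ embeds in a contact sphere $S^{2n-3}$ homotopic to the standard one. By Theorem \ref{thm:cpp}, this sphere has a contact embedding into $\R^{2n-1}$. Now apply the neighborhood theorem, and shrink the result into a Darboux ball.

(b) The manifold $N$ contains $B\times\{|\rho-a|<\epsilon\}$ for some $\epsilon>0$. If the core has order $l$, then the cover contains $B\times\Ann_l$, where $\Ann_l=(a-\epsilon,a+\epsilon)\times\R/l\Z$ carries the form $\rho\,d\theta$. If $2\epsilon l>R$, there is a symplectic embedding $\iota:D(R)\to\Ann_l$. Write $\iota^*(\rho\,d\theta)=\lambda_\C+dF$. Then
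\[
O\times D(R)^{n-3}\times D(R)\to B\times\Ann_l,\qquad (o,x,w)\mapsto\bigl(\Phi_{-F(w)}(o),\,x,\,\iota(w)\bigr)
\]
is an embedding which preserves the contact forms.
\end{proof}

\subsection{Rings around a contact submanifold}

\begin{lemma}\label{lem:place}
Let $V$ be a closed codimension $2$ contact submanifold of a closed connected $(Y^{2n-1},\xi)$. Fix a component $V_1$ and a number $0<a<\delta$. After replacing $V$ by a formally isotopic contact embedding, there is an $a$-ring $Z\subset Y-V$ with the following properties.
\begin{itemize}
\item[(i)] Its core is homotopic in $Y-V$ to the meridian of $V_1$.
\item[(ii)] If $p:\hat Y\to Y$ is a finite regular cover branched along $V$, with order $k$ along $V_1$, then every component of $p^{-1}(Z)$ is an untwisted $ka$-ring in $\hat Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Embed $B\times D(\delta)$ in $Y$, and let $Z$ be the image of $Z_a$. Its core $c$ bounds the disk $\Delta=\{b\}\times D(a)$, over which the framing extends. Move $V$ by a smooth isotopy which carries a small oriented normal disk of $V_1$ onto $\Delta$. Then push $V$ off $Z$ by an isotopy fixing $c$. The result is a formal contact embedding into $Y-Z$. By Theorem \ref{thm:cpp}, a formal isotopy within $Y-Z$ makes it genuine.

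Drag $\Delta$ along the last two isotopies. We get a disk, homotopic to $\Delta$ relative to $c$, which meets $V$ in one positive transverse point of $V_1$. The framing extends over this disk. Hence the framed core is homotopic in $\Fr(\xi|_{Y-V})$ to a small positive meridian $\mu$ in the chart \eqref{eq:branch}, framed by the constant frame of the chart. This proves (i).

Near each component of $p^{-1}(Z)$, the map $p$ is the connected $k$-fold cover of a neighborhood of $Z_a$. The formula $(\rho,\theta)\mapsto(\rho/k,k\theta)$ identifies this cover with a neighborhood of $Z_{ka}$. The $k$-th iterate of the above homotopy lifts to a homotopy from the core $\hat c$ of this $ka$-ring to a small meridian $\hat\mu$, both with the pulled back frames. Along $\hat c$ and along $\hat\mu$ the map $p$ is given by the same formula. In both places, the constant frame upstairs is obtained from the pulled back frame by $k-1$ turns in the factor $T\C$. So the framed core $\hat c$ is homotopic to $\hat\mu$ with its constant frame, which is contractible.
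\end{proof}

\begin{proposition}\label{prop:relative}
Let $(M^{2n-1},\xi)$ be closed and connected. Let $A\subset M$ be the disjoint union of a closed codimension $2$ contact submanifold and finitely many untwisted $a'$-rings, with $a'<\delta$. Then $\xi$ is homotopic rel $A$ to a contact structure with non-zero contact homology.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:tight}, $\xi$ is homotopic to some $\xi'$ with $CH(M,\xi')\neq0$. By Lemma \ref{lem:ring}(a), $(M,\xi')$ contains any number of disjoint untwisted $a'$-rings. By Lemma \ref{lem:A3}, after pulling back $\xi'$ by a diffeomorphism, it is homotopic to $\xi$ rel the rings in $A$. Now apply Lemma \ref{lem:A2} in the complement of these rings.
\end{proof}

\section{Legendrian spheres in branched covers}

\subsection{A sphere whose surgery is tight}
Let $\Sigma$ be the overtwisted sphere $S^{2n-1}$ homotopic to the standard one.

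\begin{lemma}\label{lem:model}
There is a Legendrian sphere $L_1\subset\Sigma\#\Theta$, homotopic to $L_0$, with $(\Sigma\#\Theta)_{L_1}=(S^{2n-1},\xi_\std)$.
\end{lemma}

\begin{proof}
Let $\Lambda_0\subset(S^{2n-1},\xi_\std)$ be the belt sphere of the handle attached along $L_0$. Contact $(+1)$-surgery on $\Lambda_0$ gives $\Theta$. Choose a loose sphere $\Lambda_1$ formally isotopic to $\Lambda_0$ \cite[Prop.~7.23]{CE1}. The result $\Theta_1$ of $(+1)$-surgery on $\Lambda_1$ is overtwisted by Theorem \ref{thm:cmp}(b). It contains a dual Legendrian sphere $L_1$, surgery on which gives back the standard sphere. The formal isotopy yields a diffeomorphism $(\Theta_1,L_1)\to(\Theta,L_0)$ preserving the almost-contact class. By Theorem \ref{thm:bem}, it is isotopic to a contactomorphism $\Theta_1\to\Sigma\#\Theta$.
\end{proof}

\begin{proposition}\label{prop:sphere}
Let $(M^{2n-1},\xi)$ be closed, and let $A\subset M$ be compact with non-empty connected complement. Suppose that $\xi$ is homotopic rel $A$ to $\xi'$, with $CH(M,\xi')\neq0$. Then there is a Legendrian sphere $L\subset(M-A,\xi)\#\Theta$, homotopic there to $L_0$, such that $((M,\xi)\#\Theta)_L$ has non-zero contact homology.
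\end{proposition}

\begin{proof}
All connected sums, isotopies and identifications in this proof are rel $A$. By Theorem \ref{thm:bem}, we may identify $(M,\xi)\#\Sigma$ with $(M,\xi')\#\Sigma$. Call this manifold $N$.

Apply Lemma \ref{lem:model} to each of the two descriptions of $N$. We obtain two copies $\Theta,\Theta'$, attached along Darboux balls $\mathcal B,\mathcal B'\subset N-A$, and Legendrian spheres
\[
K\subset(N-A)\#\Theta,\qquad K'\subset(N-A)\#\Theta'.
\]
They are homotopic there to the respective copies $L_0,L_0'$, and
\[
(N\#\Theta)_K=(M,\xi),\qquad (N\#\Theta')_{K'}=(M,\xi').
\]
We may move each set of data separately by a contact isotopy of $N-A$. First move $\mathcal B'$ off $K$ and off a slight enlargement of $\mathcal B$. Within this enlargement, shrink $\mathcal B$ until it misses $K'$. Finally, perturb so that $K\cap K'=\emptyset$, which is possible because $2(n-1)<2n-1$. Now $K\sqcup K'$ is a Legendrian link in $N\#\Theta\#\Theta'$.

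Surgery on $K$ alone gives $(M,\xi)\#\Theta'$. Let $L$ be $K'$, viewed in this manifold. Performing the two surgeries in the other order shows that
\[
((M,\xi)\#\Theta')_L=((M,\xi')\#\Theta)_K .
\]
The right side has non-zero contact homology by \eqref{eq:monotone}.

By Lemma \ref{lem:cancel}, the cobordism $X(N\#\Theta',K)$ is a product rel $A\times[0,1]$. It contains cylinders over $K'$ and $L_0'$, and these spheres are homotopic away from $A$ in its concave end. Hence they are homotopic away from $A$ in its convex end $(M,\xi)\#\Theta'$. Since $M-A$ is connected, the choice of the ball along which $\Theta'$ is attached is immaterial.
\end{proof}

\subsection{Making the projection loose}

\begin{proposition}\label{prop:loose}
Let $p:\hat N\to N^{2n-1}$ be a connected cover branched along $V$ as in Section \ref{ss:branched}, with order $k\geq2$ along some component of $\hat V$. Let $Z\subset N-V$ be a ring, and let $\hat L\subset\hat N-p^{-1}(V\cup Z)$ be a Legendrian sphere. Then there is a Legendrian sphere $\hat L'\subset\hat N-p^{-1}(V\cup Z)$ such that:
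\begin{itemize}
\item[(i)] $\hat L'$ is Legendrian isotopic to $\hat L$ in $\hat N$;
\item[(ii)] $\hat L'$ is homotopic to $\hat L$ in $\hat N-\hat V$;
\item[(iii)] $p$ embeds $\hat L'$ onto a Legendrian sphere which is loose in $N$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: bringing the sphere to the branch locus.} Let $\Omega\subset\hat N$ be a small ball in a chart \eqref{eq:branch} with $k\geq2$, disjoint from $\hat L\cup p^{-1}(Z)$. With $z'=z+uv/2$, the contact form is $dz'-y\,dx-v\,du$. Let $\kappa\geq0$ be a smooth proper convex function on $\R$ which vanishes near $0$. The front
\[
z'=\pm\bigl(1-|x|^2-\kappa(u)\bigr)^{3/2}
\]
defines a standard Legendrian unknot $\Lambda$, which we rescale to fit in $\Omega$. Near $\hat V=\{w=0\}$ it equals $S\times\R\subset\hat V\times\C$, where $S\subset\hat V$ is a Legendrian $(n-2)$-sphere.

We form a connected sum of $\hat L$ with $\Lambda$. A contact isotopy of the connected manifold $\hat N-(\hat L\cup p^{-1}(Z))$ brings $\Omega$ next to a cusp edge of $\hat L$ in a local front. There the two fronts have the form $\pm G^{3/2}$ over a half-space and over a disk. Join these domains by a thin neck along an arc. Their union with the neck is isotopic to the half-space, so the new front defines a Legendrian isotopic to $\hat L$.

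Transport the arc and the neck back by the contact isotopy. A small contact isotopy preserving $\hat L$ and $\Lambda$ moves the arc off $\hat V$, which has codimension $2$. Taking the neck thin enough, we obtain a sphere $\hat L_1=\hat L\#\Lambda$ which is Legendrian isotopic to $\hat L$, misses $p^{-1}(Z)$, and equals $S\times\R$ in a neighborhood of $\hat V$.

\emph{Step 2: a plane curve.} Consider the curve $\tau\subset\C-\{0\}$ given in ordinary polar coordinates by
\[
r=1/\cos(\varphi/3),\qquad |\varphi|<3\pi/2 .
\]
It is locally convex and has a single double point, at $\varphi=\pm\pi$. This point closes a loop around the origin, and the two tails lie outside the loop. Such a kink is the Lagrangian projection of a stabilized Legendrian arc. So the Legendrian lift of $\tau$ to $(\R\times\C,dz+\lambda_\C)$ meets some contact box $Q$ in the standard zigzag. Choose $R_1$ with $Q\subset\R\times\operatorname{int}D(R_1)$.

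Let $\hat\tau$ be one lift of $\tau$ under $(\rho,\theta)\mapsto(\rho/k,k\theta)$. Its polar angle is monotone and varies by $3\pi/k<2\pi$, so $\hat\tau$ is embedded. Extend the arc $\hat\tau\cap D(kR_1)$ to an embedded curve $\gamma$ which meets $D(kR_1)$ only in this arc, agrees with the real axis outside a compact set, and satisfies $\int_\gamma\lambda_\C=0$. Then $\gamma$ is the image of the real axis under a compactly supported Hamiltonian isotopy. Its Legendrian lift $\tilde\gamma$ is thus Legendrian isotopic to $\{0\}\times\R$ with compact support. After translating $Q$ in $z$, the image of $\tilde\gamma$ under the branched covering meets $Q$ in exactly one zigzag $\Gamma$.

\emph{Step 3: leaving the branch locus.} Identify a neighborhood of $S$ in $\hat V$, preserving contact forms, with a neighborhood of the zero section in $T^*S\times\R$. A neighborhood of $S$ in $\hat N$ becomes $U\times U'\subset T^*S\times(\R\times\C)$. Here $\hat L_1$ is $S\times\{0\}\times\R$, and $p$ acts only on $\C$. Replace $\{0\}\times\R$ by the image of $\tilde\gamma$ under $(z,w)\mapsto(t^2z,tw)$, and call the result $\hat L_2$.

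For small $t$, the isotopy from Step 2 fits in $U'$, so $\hat L_2$ satisfies (i). It misses $\hat V$ because $0\notin\gamma$. It is the connected sum of $\hat L$ with an $(n-1)$-sphere in $\Omega-\hat V\simeq S^1$. That sphere is null-homotopic there since $n\geq3$, which gives (ii).

For small $t$, the only part of $\hat L_2$ lying over the tube $\{\rho\leq t^2R_1\}$ around $V$ is the part coming from $\hat\tau$. Hence the Legendrian immersion $p|_{\hat L_2}$ meets $U\times Q_t\subset N$ in the single embedded sheet $S\times\Gamma_t$. By \eqref{eq:loose}, it has a loose chart.

Generic Legendrian immersions are embeddings. So a small Legendrian regular homotopy, supported away from the loose chart, removes the double points of $p|_{\hat L_2}$. It lifts to a small Legendrian isotopy of $\hat L_2$, whose result is the required $\hat L'$.
\end{proof}

\section{Construction of the embeddings}

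We now work in the setting of Theorem \ref{thm:main} and identify $V$ with $i(V)$. Let $V_1$ be a component whose meridian $\mu\in G:=\pi_1(Y-V)$ is unbounded.

\begin{construction}\label{con:main}
Fix $d\geq1$. The finitely generated group $G$ has finitely many subgroups of index at most $d$. Choose a normal subgroup $H$ of finite index which is contained in all of them and does not contain $\mu$. Let $k\geq2$ be the order of $\mu$ in $G/H$.

Apply Lemma \ref{lem:place} with $a=\delta/(2k)$. We still write $V$ for the new submanifold, and transport $H$ along the underlying smooth isotopy. Let $Z$ be the resulting ring. Form $N=Y\#\Theta$ away from $V\cup Z$. Since $\Theta$ is simply connected, $\pi_1(N-V)=G$. Let $p:\hat N\to N$ be the branched cover defined by $H$, and put $A=p^{-1}(V\cup Z)$.

The manifold $\hat N$ is the connected sum of the branched cover $\hat Y$ with $|G/H|$ copies of $\Theta$. Single out one copy and write $\hat N=M\#\Theta$. The components of $p^{-1}(Z)$ are untwisted $(\delta/2)$-rings in $\hat Y$, and hence in $M$ by general position. Propositions \ref{prop:relative} and \ref{prop:sphere} give a Legendrian sphere $\hat L\subset\hat N-A$, homotopic there to a lift of $L_0$, with $CH(\hat N_{\hat L})\neq0$.

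Let $\hat L'$ be obtained from $\hat L$ by Proposition \ref{prop:loose}, and put $L=p(\hat L')$. The sphere $L$ misses $V\cup Z$, is homotopic to $L_0$ in $N-V$, and is loose in $N$. Let $Y'=N_L$. It contains a copy of a neighborhood of $V\cup Z$.
\end{construction}

\begin{lemma}\label{lem:ambient}
There is a contactomorphism $Y'\to(Y,\xi)$ whose restriction to $V$ is formally isotopic to the inclusion $V\subset Y$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cancel}, we may identify $X(Y,L)$ with $Y\times[0,1]$ rel $Y\times\{0\}\cup V\times[0,1]$. This identifies $Y'$ with $(Y,\xi_1)$, where $\xi_1=\xi$ near $V$. Up to contractible choices, a symplectic form on $Y\times[0,1]$ induces an almost-contact structure on each slice $Y\times\{t\}$. We get a path $\eta_t$ from $\xi$ to $\xi_1$ which is constant near $V$.

The cobordism is flexible, since its only critical handle is attached along the loose sphere $L$. The Weinstein homotopy of Theorem \ref{thm:ce}(b) gives a family $\eta_{t,s}$ with $\eta_{t,0}=\eta_t$ and $\eta_{0,s}=\xi$, in which all $\eta_{t,1}$ and all $\eta_{1,s}$ are contact structures. So $\eta_t$ is homotopic, with fixed endpoints, to a path of contact structures. Now apply Lemma \ref{lem:A1}.
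\end{proof}

\begin{lemma}\label{lem:degree}
We have $d<\ot(Y'-V)<\infty$.
\end{lemma}

\begin{proof}
The cobordism $X(Y,L)-V\times[0,1]$ identifies $\pi_1(Y'-V)$ with $G$. The cover of $Y'-V$ defined by $H$ is an open subset of the manifold $\hat Y'$ obtained from $\hat N$ by Legendrian surgery on all $|G/H|$ lifts of $L$. One of these lifts is $\hat L'$, and $\hat N_{\hat L'}\cong\hat N_{\hat L}$ has non-zero contact homology. Attaching handles along the other lifts, we get $CH(\hat Y')\neq0$ from \eqref{eq:monotone}. So this cover is tight. It covers every connected cover of degree at most $d$, and overtwisted disks lift to covers. This proves the first inequality.

The manifold $Y'-V$ contains the ring $Z$, whose core is conjugate to $\mu$ in $G$. Since $\mu$ has arbitrarily large order in finite quotients, Lemma \ref{lem:ring}(b) gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
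Let $j_d$ be the restriction to $V$ of the contactomorphism in Lemma \ref{lem:ambient}. It is formally isotopic to $i$ by Lemmas \ref{lem:place} and \ref{lem:ambient}, and it satisfies the stated inequalities by Lemma \ref{lem:degree}. Hence $\ot(Y-j_d(V))$ takes infinitely many values as $d$ varies. Contact isotopic submanifolds have contactomorphic complements, so the last assertions follow.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:sphere} and \ref{cor:binding}]
By Theorem \ref{thm:cpp}, each formal class contains a contact embedding. If $b_2(Y)=0$, then $H_{2n-3}(Y;\Q)=0$, so its image has an unbounded meridian. The submanifolds in Corollary \ref{cor:binding} bound oriented hypersurfaces, so they also have unbounded meridians. Theorem \ref{thm:main} applies in both cases.
\end{proof}

\appendix
\section{Homotopies of almost-contact structures}

We record three routine lemmas which translate between formal embeddings and relative homotopies. They use the fact that a family of almost-contact structures on $N$ can be lifted to a family of automorphisms of $TN$, extending a given lift on a deformation retract of the parameter space.

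\begin{lemma}\label{lem:A1}
Let $V$ be a contact submanifold of a closed $(N,\xi_0)$, and let $\eta_t$ be a homotopy rel $V$ from $\xi_0$ to a contact structure $\xi_1$. Suppose that $\eta_t$ is homotopic, with fixed endpoints, to a path of contact structures $\xi_t$. Then some contactomorphism $(N,\xi_1)\to(N,\xi_0)$ restricts on $V$ to an embedding formally isotopic to the inclusion.
\end{lemma}

\begin{proof}
By Gray's theorem, $\xi_t=(\psi_t)_*\xi_0$ for an isotopy $\psi_t$. Lift the homotopy of paths to automorphisms $g_{t,s}$ of $TN$, with $g_{t,0}=g_{0,s}=g_{1,s}=\mathrm{id}$ and $(g_{t,1})_*\eta_t=\xi_t$. Then $(\psi_t^{-1}|_V,\ d\psi_t^{-1}\circ g_{t,s}|_{TV})$ is a path of formal contact embeddings into $(N,\xi_0)$ from the inclusion to $\psi_1^{-1}|_V$.
\end{proof}

\begin{lemma}\label{lem:A2}
Let $\xi_0,\xi_1$ be contact structures on $N^{2n-1}$ joined by a compactly supported homotopy. Let $V$ be a closed codimension $2$ contact submanifold for $\xi_0$. Then there is a compactly supported diffeomorphism $\psi$ such that $\psi^*\xi_1$ is joined to $\xi_0$ by a compactly supported homotopy rel $V$.
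\end{lemma}

\begin{proof}
Consider compactly supported pairs $(\psi,G_s)$, where $\psi$ is a diffeomorphism and $G_s$ is a path of automorphisms of $TN$ covering $\psi$, with $G_0=d\psi$ and $G_1^*\xi_1=\xi_0$. The given homotopy lifts to such a pair with $\psi=\mathrm{id}$. Each pair restricts to a formal contact embedding $V\to(N,\xi_1)$. By isotopy and homotopy extension, formal isotopies lift to paths of pairs. By Theorem \ref{thm:cpp}, we may therefore assume that $G_s|_{TV}=d\psi|_{TV}$ for all $s$.

By the tubular neighborhood theorem, the path $G_s$ along $V$ is the derivative of an isotopy of $\psi$ which is fixed on $V$. After this isotopy, we may assume that $G_s=d\psi$ on all of $TN|_V$. The homotopy $G_s^*\xi_1$ from $\psi^*\xi_1$ to $\xi_0$ is now constant at the points of $V$. The linear interpolation between contact forms for $\psi^*\xi_1$ and $\xi_0$ is contact near $V$, and it too is constant at the points of $V$ as an almost-contact structure. Moser's argument realizes it near $V$ by an isotopy fixing $V$. We may thus assume in addition that $\psi^*\xi_1=\xi_0$ near $V$. A tubular neighborhood deformation retracts to $V$, so the homotopy can then be made constant near $V$.
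\end{proof}

\begin{lemma}\label{lem:A3}
Let $\xi_0,\xi_1$ be homotopic contact structures on a closed connected $M^{2n-1}$, each containing $l$ disjoint untwisted $a$-rings. Then there is a diffeomorphism $\psi$ such that $\psi^*\xi_1$ is homotopic to $\xi_0$ rel the rings of $\xi_0$.
\end{lemma}

\begin{proof}
Let $T$ consist of $l$ copies of a small neighborhood $S^1\times D^{2n-2}$ of $Z_a$. Let $e_j:T\to(M,\xi_j)$, $j=0,1$, be the given contact embeddings, and let $\eta_s$ be the homotopy. Since all the framed cores are contractible, those of $e_0$ and $e_1$ are joined by a path $\ell_s$ of collections of loops in $\Fr(\eta_s)$. Add a positively transverse vector to view these as loops of frames of $TM$.

By the Smale--Hirsch theorem and general position for circles, $\ell_s$ is homotopic, with fixed endpoints, to the path of framed cores of a smooth isotopy $e_s$ from $e_0$ to $e_1$. Each framed loop in this homotopy defines a bundle map from $TT$ along a core to $TM$. Pulling back $\eta_s$ by these maps contracts the loop $s\mapsto e_s^*\eta_s$ of almost-contact structures along the cores. Hence this loop is contractible over $T$.

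Write $e_s=\psi_s\circ e_0$ for an ambient isotopy $\psi_s$. The homotopy $\psi_s^*\eta_s$ from $\xi_0$ to $\psi_1^*\xi_1$ restricts to a contractible loop over $e_0(T)$. By homotopy extension, it can be made constant there.
\end{proof}

\end{document}
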